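\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\Ad{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\N{\mathfrak{N}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\ccc{\mathfrak{c}}
\newcommand\eee{\mathfrak{e}}
\newcommand\mmm{\mathfrak{m}}
\newcommand\nnn{\mathfrak{n}}
\newcommand\xx{\mathbf{x}}
\newcommand\fin{\mathrm{fin}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\eps{\epsilon}
\newcommand{\Esix}{{\mathbf E}_6}
\newcommand{\ft}[1]{\widehat{#1}}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\setcounter{tocdepth}{1}

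\title[The height zeta function of the $\Esix$ cubic surface]{On the height zeta function of the $\Esix$ cubic surface over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Over any number field, we show that the height zeta function of the cubic surface of type $\Esix$ continues meromorphically up to the natural boundary $\Re s=4/5$, and we deduce Manin's conjecture with a power saving.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S\subset\PP^3_K$ be a cubic surface over a number field $K$, with at most rational double points, and let $U$ be obtained from $S$ by removing its lines. Given a height $H$, the distribution of rational points is measured by
\[
N_{U,H}(B):=|\{\xx\in U(K)\mid H(\xx)\le B\}|\quad\text{and}\quad Z(s):=\sum_{\xx\in U(K)}H(\xx)^{-s}.
\]
If $U(K)$ is dense, the conjecture of Manin \cite{FMT} and Peyre \cite{Pe} asserts that $N_{U,H}(B)\sim c_{S,H}B(\log B)^{\rho-1}$, with an explicit constant and with $\rho$ the Picard rank of the minimal desingularization. A power saving in this formula continues $Z(s)$ beyond $\Re s=1$. In turn, the singularities of $Z(s)$ limit the accuracy of any asymptotic formula. One would therefore like to know the exact domain of meromorphy of $Z(s)$.

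For the toric surface $x_0^3=x_1x_2x_3$, the conjecture is known over all number fields \cite{BT,Fr}. Over $\QQ$, de la Bret\`eche and Swinnerton-Dyer \cite{BSD} showed that its height zeta function has the natural boundary $\Re s=3/4$.

This article concerns the surface
\begin{equation}\label{eq:S}
S:\quad x_0^2x_2+x_1x_2^2+x_3^3=0,
\end{equation}
which has a singularity of type $\Esix$ and a single line $x_2=x_3=0$. It is not an equivariant compactification of a group \cite{DL}, and it is covered neither by \cite{CLT} nor by the recent general results of \cite{TTT}. Over $\QQ$, de la Bret\`eche, Browning and Derenthal \cite{BBD} proved Manin's conjecture for $S$ with error term $O(B^{10/11+\eps})$, and described $Z(s)$ for $\Re s>43/48$. Derenthal and Frei \cite{DF} treated imaginary quadratic fields. Their error term $O(B(\log B)^5\log\log B)$ gives no continuation of $Z(s)$. Both articles count points on universal torsors; see \cite{FP} for that method over general number fields.

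We determine the domain of meromorphy of $Z(s)$ over every number field. We allow all heights of the form
\begin{equation}\label{eq:H}
H(\xx)=\prod_v\|\xx\|_v^{d_v}.
\end{equation}
Here $\|\cdot\|_v$ is any norm on $K_v^4$, ultrametric for finite $v$ and equal to the maximum norm for almost all $v$. The exponent $d_v$ is $2$ for complex $v$ and $1$ otherwise. No smoothness is assumed. Taking the maximum norm everywhere gives the usual Weil height.

We identify $U$ with the affine plane via $(x,y)\mapsto(y:x^3-y^2:1:-x)$. With self-dual Haar measures, put
\[
H_v(x,y):=\|(y,x^3-y^2,1,-x)\|_v^{d_v},\qquad I_v(s):=\int_{K_v^2}H_v(x,y)^{-s}\dd x\dd y .
\]

\begin{theorem}\label{thm:main}
Let $K$ be a number field of degree $d$, let $S$ be the surface \eqref{eq:S} over $K$, and let $H$ be a height as in \eqref{eq:H}.
\begin{enumerate}
\item The series $Z(s)$ converges for $\Re s>1$ and continues meromorphically to $\Re s>4/5$. It has no meromorphic continuation to a neighborhood of any point of the line $\Re s=4/5$.
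\item There is a polynomial $P$ of degree $6$ such that, for $B\ge2$ and $\eps>0$,
\[
N_{U,H}(B)=BP(\log B)+O\bigl(B^{1-\frac1{9d+12}+\eps}\bigr).
\]
With $q_v$ the size of the residue field at $v$, its leading coefficient is
\[
c_{S,H}=\frac{(\operatorname{Res}_{s=1}\zeta_K(s))^7}{6220800}\prod_{v\mid\infty}I_v(1)\prod_{v\nmid\infty}\Bigl(1-\frac1{q_v}\Bigr)^7I_v(1).
\]
\end{enumerate}
\end{theorem}

This is Peyre's constant: $1/6220800$ is the effective cone constant \cite[Lemma 1]{BBD}, and the $I_v(1)$ are the local Tamagawa volumes, as $\mathrm dx\wedge\mathrm dy$ is the residue form of $S$ up to sign.

We do not claim that the exponent in (2) is optimal. It is dictated by the known bounds for $\zeta_K$ in the critical strip, and for the usual Weil height over $\QQ$ the exponent of \cite{BBD} is smaller. With a smooth cutoff this loss disappears. Let $\Theta_K\in[1/2,1]$ be the supremum of the real parts of the zeros of $\zeta_K$.

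\begin{theorem}\label{thm:smooth}
There is a polynomial $\widetilde P$ of degree $6$, with leading coefficient $c_{S,H}$, such that
\[
\sum_{\xx\in U(K)}e^{-H(\xx)/B}=B\widetilde P(\log B)+O\bigl(B^{(8+\Theta_K)/10+\eps}\bigr).
\]
Suppose that $H$ is the usual Weil height, and that $K/\QQ$ is abelian or $\Theta_K=1/2$. Then neither this error term nor the one in Theorem \ref{thm:main} is $O(B^\theta)$ for any $\theta<17/20$.
\end{theorem}

Thus the exponent is at most $9/10$ for every number field. Under the Riemann hypothesis for $\zeta_K$ it is $17/20$, which is best possible for the Weil height. Both theorems rest on the following comparison of $Z(s)$ with an Euler product.

\begin{theorem}\label{thm:key}
Let $I(s):=\prod_vI_v(s)$. Then $Z(s)-I(s)$ continues holomorphically to $\Re s>7/9$, except for at most a simple pole at $s=1$. For $7/9+\eps\le\Re s\le2$ and $|s-1|\ge\eps$, it is $O(|s|^d)$.
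\end{theorem}

What matters here is that $7/9<4/5$. The proof uses no torsors. As in the work of Chambert-Loir and Tschinkel \cite{CLT}, we apply Poisson summation on $K^2$. However, translations in $x$ do not extend to $S$, so the dual variables $(a,b)$ are not confined to a lattice. For large $|a|_v$, the local Fourier transform oscillates like $\psi_v(4a^3/27b^2)$. The product of these factors over all $v$ is $1$. We may therefore remove them and apply Poisson summation a second time. The new sum runs over a lattice, and its terms contain quadratic Hecke $L$-functions, which supply the continuation.

Reciprocity for cubic phases is a known device, see for example \cite{He}, and additive reciprocity is applied to height zeta functions in \cite{Wa}. The quadratic $L$-functions arise from counting square roots, as in Zagier's article \cite{Za}. The natural boundary of $I(s)$ is found by Estermann's method of accumulating local zeros \cite{Es}, \cite[Chapter 5]{dSW}.

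Section \ref{sec:formula} contains the summation formula, and Sections \ref{sec:finite} and \ref{sec:infinite} the local estimates. Theorem \ref{thm:key} is proved in Section \ref{sec:sums}. We study $I(s)$ in Section \ref{sec:integral} and conclude in Section \ref{sec:proof}.

\subsection{Notation}
Let $\Ad=K_\infty\times\Ad_\fin$ be the adele ring and $\psi=\prod_v\psi_v$ the standard character of $\Ad/K$. We often drop the index $v$. For finite $v$, $|\cdot|$ is the normalized absolute value, $\OO_v$ the valuation ring and $q=q_v$. For $v\mid\infty$, $|\cdot|$ is the usual absolute value. In both cases, $|\cdot|_v:=|\cdot|^{d_v}$. We write $\N$ for the absolute norm of ideals and elements, $\rad\nnn$ for the radical of an ideal $\nnn$, and $H_\fin:=\prod_{v\nmid\infty}H_v$.

A finite place $v$ is \emph{good} if it is unramified over $\QQ$, does not divide $6$, and $\|\cdot\|_v$ is the maximum norm. The remaining finite places are \emph{bad}. For a function $f$ on $R^2$, where $R$ is one of $K_v,K_\infty,\Ad_\fin,\Ad$, put
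\[
f^b(x):=\int_Rf(x,y)\psi(by)\dd y,\qquad\ft f(a,b):=\int_Rf^b(x)\psi(ax)\dd x .
\]
Implied constants may depend on $K$, $H$, a small $\eps>0$ and an arbitrarily large $A>0$. They never depend on $v$.

\section{A summation formula}\label{sec:formula}

For a function $\Phi$ on $\Ad^2$, let
\[
\cN(\Phi):=\sum_{(x,y)\in K^2}\Phi(x,y),\qquad\cM(\Phi):=\sum_{x\in K}\Phi^0(x),\qquad\cD(\Phi):=\cN(\Phi)-\cM(\Phi).
\]
For $R$ as above, with module $|\cdot|_R$, and for $b\in R^\times$, $k\in R$, define
\[
Wf(b,k):=|3b|_R^{-1}\int_R\ft f(a,b)\,\psi\Bigl(-\frac{4a^3}{27b^2}-\frac{ka}{9b^2}\Bigr)\dd a .
\]
By Plancherel's theorem,
\begin{equation}\label{eq:plancherel}
\|Wf(b,\cdot)\|_2=\|f^b\|_2 .
\end{equation}

\begin{prop}\label{prop:formula}
For every Schwartz--Bruhat function $\Phi$ on $\Ad^2$,
\[
\cD(\Phi)=\sum_{b\in K^\times}\sum_{k\in K}W\Phi(b,k).
\]
\end{prop}

\begin{proof}
Poisson summation gives $\cD(\Phi)=\sum_{b\ne0}\sum_a\ft\Phi(a,b)$. For fixed $b$, the function $a\mapsto\ft\Phi(a,b)\psi(-4a^3/27b^2)$ is Schwartz--Bruhat on $\Ad$ and agrees with $\ft\Phi(a,b)$ on $K$. Apply Poisson summation to it, write the dual variable as $-k/9b^2$, and note that $|3b|_\Ad=1$.
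\end{proof}

A \emph{box} with radii $(r_v)_{v\mid\infty}$ is a product of closed balls of radius $r_v$ in $K_v$. Its \emph{size} is $V=\prod_vr_v^{d_v}$. We need some standard facts; the second is a form of the large sieve.

\begin{lemma}\label{lem:box}
Let $\aaa$ be a nonzero fractional ideal.
\begin{enumerate}
\item A box of size $V$ contains $\ll1+V/\N\aaa$ elements of any coset of $\aaa$. If it is centered at $0$, it contains $\ll V/\N\aaa$ nonzero elements of $\aaa$. Any box of size $V$ contains $\ll_\aaa1+V^{1/2}$ elements $k\in\aaa$ for which $-k$ is a square in $K$.
\item Let $g\in L^2(K_\infty)$ be supported in a box with radii $(r_v)$ and size $V$. If $\mathcal K\subset K_\infty$ has at most $N$ points in each box with radii $(1/r_v)$, then $\sum_{k\in\mathcal K}|\ft g(k)|^2\ll NV\|g\|_2^2$.
\item The sum $\sum_\nnn\N\nnn^{-\eps}\N(\rad\nnn)^{-1}$ over nonzero integral ideals converges. For $T\ge2$, the sum of $\prod_{v\nmid\infty,\,|b|_v<1}q_v^{-1}$ over all nonzero $b\in\aaa$ with $\max_{v\mid\infty}|b_v|\le T$ is $\ll_\aaa T^\eps$.
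\end{enumerate}
\end{lemma}

\begin{proof}
(1) Nonzero elements of $\aaa$ have norm at least $\N\aaa$. So a box whose size is a small multiple of $\N\aaa$ meets a coset at most once, and we cover the given box by such boxes. If a box centered at $0$ contains a nonzero element of $\aaa$, then $V\ge\N\aaa$. If $-\kappa^2$ and $-\kappa_0^2$ lie in $\aaa$ and in the box, then $\kappa$ lies in a fixed fractional ideal and $\min_\pm|\kappa_v\pm\kappa_{0,v}|\le\sqrt{2r_v}$ for all $v\mid\infty$. This gives the last claim.

(2) By translating and scaling, we may assume that the box is the unit box at $0$. Let $\chi\in C_c^\infty(K_\infty)$ equal $1$ on it. Then $\ft g=\ft g*\ft\chi$, so $|\ft g(k)|^2\ll\int|\ft g(t)|^2|\ft\chi(k-t)|\dd t$. Now sum over $k$.

(3) The series has Euler factors $1+O(q^{-1-\eps})$. By Dirichlet's unit theorem, each ideal is generated by $\ll_\aaa(\log T)^d$ of the elements $b$.
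\end{proof}

\section{The finite places}\label{sec:finite}

For any place $v$ and $(x,y)\in K_v^2$, put
\[
\ell:=\max\{1,|x|_v\}^{1/2},\qquad m:=\max\bigl\{1,\min_\pm|y\pm x^{3/2}|_v\bigr\},
\]
with $|\cdot|_v$ extended to an algebraic closure. Factoring $x^3-y^2$, we find
\begin{equation}\label{eq:size}
H_v(x,y)\asymp m\max\{\ell^3,m\},\qquad\max\{1,|x|_v,|y|_v\}\ll\max\{\ell^3,m\}.
\end{equation}
For good $v$, the first relation is an equality. Given $x$ and $T\ge1$, the set of $y$ with $m\le T$ is a union of at most two balls of measure $\ll T$. Hence
\begin{equation}\label{eq:fibre}
\int_{K_v}H_v(x,y)^{-\sigma}\dd y\ll_\sigma
\begin{cases}\ell^{3-6\sigma}&\text{if }1/2<\sigma<1,\\ \ell^{-3\sigma}&\text{if }\sigma>1.\end{cases}
\end{equation}

For the rest of this section, $v$ is finite. Let $z,z'$ be complex numbers with $\sigma:=\Re z\in[1/2+\eps,2]$ and $\Re z'=0$, and put
\[
h(x,y)=h_v(x,y):=H_v(x,y)^{-z}\max\{1,|x|\}^{-z'}.
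\]
For $j\ge0$, let $h_j=h_{v,j}$ be equal to $h$ where $\ell^2=q^j$, and to $0$ elsewhere. Each $h_j$ is integrable.

\subsection{The frequencies $b\ne0$}

\begin{lemma}\label{lem:support}
There are constants $C_v\ge1$, with $C_v=1$ for good $v$, such that the following holds for all $j\ge0$ and $b\ne0$. We have $\ft{h_j}(a,b)=0$ unless $|b|\le C_v$ and $|a|\le C_v\max\{1,|b|q^{j/2}\}$. Moreover, $Wh_j(b,k)=0$ unless $|k|\le C_v$.
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} and \emph{small} refer to thresholds depending only on $v$. For good $v$, both mean ``of absolute value at most $1$''. Choose $C$ large and then a small $c\in\OO_v\smallsetminus\{0\}$, taking $C=c=1$ for good $v$. Let
\[
\mathcal C:=\{(t^2,t^3+y')\mid|t|>C,\ |y'|\le|t|\}.
\]
We partition $\mathcal C$ into cells of type (a) and its complement into cells of type (b):
\begin{enumerate}
\item[(a)] $\{(t^2,t^3+y')\mid t\in t_0+c\OO_v,\ y'\in y_0+c\OO_v\}$;
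\item[(b)] $(x_0+c\OO_v)\times(y_0+ce\OO_v)$, where $|e|$ is the least power of $q$ with $|e|^2\ge\max\{1,|x_0|\}$.
\end{enumerate}
This is possible because moving $x=t^2$ by an element of $c\OO_v$ moves $t^3$ by an element of $t\OO_v$.

Both $\ell$ and $H_v$ are constant on each cell. For good $v$, this follows from \eqref{eq:size}, since $m$ is constant. For bad $v$, the vector $(y,x^3-y^2,1,-x)$ varies by $O(|c|\ell^3m)$ on a cell (a) and by $O(|c|\ell\max\{\ell^3,m\})$ on a cell (b). As $m\gg\ell$ outside $\mathcal C$, the variation is $O(|c|H_v)$ in both cases, so the norm does not change.

Thus $h_j$ is an $L^1$-convergent linear combination of characteristic functions $f$ of cells. It suffices to prove the first claim for such $f$, and to show that
\[
g(a):=\ft f(a,b)\psi(-4a^3/27b^2)
\]
is invariant under $a\mapsto a+9b^2\theta$ for small $\theta$. Indeed, this invariance implies $Wh_j(b,k)=\psi(-k\theta)Wh_j(b,k)$.

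For a cell (b), $\ft f(a,b)$ is a constant multiple of $\psi(ax_0+by_0)$ if $ac$ and $bce$ lie in the inverse different, and is $0$ otherwise. This condition is invariant, and it makes $a$, $b$ and $b^2x_0$ bounded. The phase of $g$ changes by
\[
9b^2x_0\theta-4a^2\theta-36ab^2\theta^2-108b^4\theta^3,
\]
which lies in $\OO_v$ for small $\theta$.

For a cell (a), the Jacobian $|2t|$ is constant. The integral over $y'$ vanishes unless $b$ is bounded, and it does not depend on $a$. There remains $\int_{t_0+c\OO_v}\psi(p(t))\dd t$, where
\begin{equation}\label{eq:phase}
p(t):=at^2+bt^3=\frac{4a^3}{27b^2}+b(t-t_*)^2\Bigl(t+\frac{t_*}2\Bigr),\qquad t_*:=-\frac{2a}{3b}.
\end{equation}
If $t_0\ne t_*$, then $p'(t_0)=3bt_0(t_0-t_*)$ and
\[
p(t_0+t)=p(t_0)+p'(t_0)\Bigl(t+\Bigl(\frac1{t_0}+\frac1{t_0-t_*}\Bigr)\frac{t^2}2+\frac{t^3}{3t_0(t_0-t_*)}\Bigr).
\]
Suppose that $|b(t_0-t_*)|$ exceeds a suitable constant, which is $1$ for good $v$. Then the polynomial in the outer brackets maps $c\OO_v$ isometrically onto itself, and $\psi$ is nontrivial on $p'(t_0)c\OO_v$. So the integral vanishes.

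We may therefore assume that $b(t_0-t_*)=bt_0+2a/3$ is bounded. This gives the bound for $a$. The substitution $a\mapsto a+9b^2\theta$ replaces $t_*$ by $t_*-6b\theta$ and preserves this assumption. If we also replace $t$ by $t-6b\theta$, the phase of $g$ changes by $-9\theta b^2(t-t_*)^2\in\OO_v$.
\end{proof}

Let $\ccc$ be the fractional ideal of all $k\in K$ with $|k|_v\le C_v$ for every finite $v$.

\begin{lemma}\label{lem:ramified}
Let $b\ne0$. Then $h^b(x)\ll\min\{1,\ell^{-3\sigma}|b|^{-1/2}\}$. If $v$ is bad or $|b|<1$, then
\begin{equation}\label{eq:ramified}
\sum_{j\ge0}\max\{1,|b|q^{j/2}\}^{1/2}\|h_j^b\|_2\ll(q|b|)^{-1/2}.
\end{equation}
In this case $\ft h(\cdot,b)$ is integrable, $Wh(b,k)=\sum_jWh_j(b,k)$ is holomorphic in $z$, and $Wh(b,k)\ll|b|^{-1}(q|b|)^{-1/2}$.
\end{lemma}

\begin{proof}
We split the integral over $y$ according to the value $T\in q^{\ZZ/2}$ of $m$, and claim that
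\begin{equation}\label{eq:shells}
h^b(x)\ll\sum_T\min\{T,|b|^{-1}\}\,(T\max\{\ell^3,T\})^{-\sigma}.
\end{equation}
For good $v$, the function $h(x,\cdot)$ is constant on $\{m=T\}$. This set is a difference of two unions of at most two balls, and the integral of $\psi(by)$ over any ball has modulus at most $|b|^{-1}$. For bad $v$, by \eqref{eq:size}, both the set and the restriction of $h(x,\cdot)$ to it are invariant under translations of size a small multiple of $T$. So the set contributes only if $T|b|\ll1$. This proves \eqref{eq:shells}. Bounding the minimum by $T$ or by $(T/|b|)^{1/2}$ gives the first assertion.

Let $\beta_j$ be the $j$-th term of \eqref{eq:ramified}. We may assume $|b|\le C_v$. The first assertion gives
\[
\beta_j^2\ll\max\{q^{-j/2},|b|\}\,|b|^{-1}q^{-3j\eps},
\]
which suffices if $v$ is bad or $j\ge2$. Let $v$ be good and $|b|\le1/q$. Then $\beta_0\ll1$. For $j=1$ we have $m\ge q^{3/2}$, so \eqref{eq:shells} yields $\beta_1^2\ll q\min\{1,q^{-3}|b|^{-2}\}\le(q|b|)^{-1}$. This proves \eqref{eq:ramified}. Finally, $\|\ft{h_j}(\cdot,b)\|_1\ll\beta_j$ by Lemma \ref{lem:support} and the Cauchy--Schwarz inequality.
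\end{proof}

For nonzero $b\in\ccc$, let $\Sigma_b$ be the set of finite $v$ that are bad or satisfy $|b|_v<1$.

\begin{lemma}\label{lem:unramified}
Let $b,k\in\ccc$ with $b\ne0$. The product $\Lambda(b,k):=\prod_{v\nmid\infty,\,v\notin\Sigma_b}Wh_v(b,k)$ is holomorphic in $z$ and $O(1)$ for $\sigma\ge2/3+\eps$. If $-k$ is not a square in $K$, it continues holomorphically to $\sigma\ge1/2+\eps$, where
\[
\Lambda(b,k)\ll(\N b\,\N k)^\eps\bigl(\N k\,(1+|z|+|z'|)^d\bigr)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $v\notin\Sigma_b$, so that $v$ is good and $|b|=1$. If $|x|\le1$, then $H_v=\max\{1,|y|\}^2$ and
\begin{equation}\label{eq:unit}
h^b(x)=1-q^{-2z}.
\end{equation}
If $|x|>1$, then $h(x,\cdot)$ is constant on balls of radius $q$, except on the two balls $|y\pm t^3|\le q$ when $x=t^2$. On these, $H_v=|t|^3\max\{1,|y\pm t^3|\}$. Hence $h^b(x)=0$ for nonsquare $x$, and
\[
h^b(t^2)=(1-q^{-z})|t|^{-3z-2z'}\bigl(\psi(bt^3)+\psi(-bt^3)\bigr).
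\]
With $z_1:=3z+2z'-1$, it follows that
\[
\ft h(a,b)=(1-q^{-2z})\mathbf 1_{\OO_v}(a)+(1-q^{-z})\int_{|t|>1}|t|^{-z_1}\psi(p(t))\dd t .
\]
As we saw after \eqref{eq:phase}, only the coset $t_*+\OO_v$ can contribute. It lies in the domain of integration precisely when $|a|>1$. Since $p(t_*+t)=4a^3/27b^2-at^2+bt^3$, the integral is then
\[
|a|^{-z_1}\psi\Bigl(\frac{4a^3}{27b^2}\Bigr)\int_{\OO_v}\psi(-at^2)\dd t .
\]
The Gauss integral has modulus $|a|^{-1/2}$, so
\begin{equation}\label{eq:L1}
\|\ft h(\cdot,b)\|_1=1+O(q^{-2\sigma}+q^{3/2-3\sigma}).
\end{equation}
Let $\nu_n$ be the number of square roots of $-k$ modulo the $n$-th power of the maximal ideal. Then $\int_{|a|\le q^n}\int_{\OO_v}\psi(-a(t^2+k/9b^2))\dd t\dd a=\nu_n$, and therefore
\[
Wh(b,k)=1-q^{-2z}+(1-q^{-z})\sum_{n\ge1}(\nu_n-\nu_{n-1})q^{-nz_1}.
\]
Let $\chi_k$ be the character of $K(\sqrt{-k})/K$. If $|k|=1$, the sum equals $\chi_k(v)q^{-z_1}$. If $|k|<1$, then $\nu_0=\nu_1=1$ and $\nu_n\le2q^{n/2}$, so the sum is $O(q^{3-6\sigma})$. This proves the first claim.

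For $|k|=1$ we also get $(1-\chi_k(v)q^{-z_1})Wh(b,k)=1+O(q^{-1-2\eps})$. So for $k\ne0$, $\Lambda(b,k)$ is $L(z_1,\chi_k)$ times a holomorphic function that is $O((\N b\,\N k)^\eps)$. If $\chi_k$ is nontrivial, its $L$-function is entire and its conductor has norm $\ll\N k$. The convexity bound \cite[Chapter 5]{IK} gives $L(z_1,\chi_k)\ll(\N k\,(1+|z_1|)^d)^{1/4}$ for $\Re z_1\ge1/2+3\eps$.
\end{proof}

\subsection{The frequency $b=0$}
Now let $z'=0$, and write $u:=q^{1-z}$, $r:=q^{-z}$. For good $v$, we have $H_v=\max\{1,|x|^3,|y|^2\}$, except when $x=t^2$ with $|t|>1$ and $|y\pm t^3|<|t|^3$. In that case $H_v=|t|^3\max\{1,|y\pm t^3|\}$. Put $A_0:=(1-r^2)/(1-ur)$ and $A_1:=(1-r)/(1-u)$. Summing geometric series gives
\begin{equation}\label{eq:explicit}
h^0(x)=\begin{cases}
A_0,&|x|\le1,\\
q^{3n+1}r^{6n+3}(1-r)(1+u)/(1-ur),&|x|=q^{2n+1}>1,\\
q^{3n}r^{6n}A_0,&|x|=q^{2n}>1,\ x\text{ a nonsquare},\\
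q^{3n}r^{6n}(A_0-2A_1)+2r^{3n}A_1,&|x|=q^{2n}>1,\ x\text{ a square},
\end{cases}
\end{equation}
where the singularity at $u=1$ is removable.

\begin{lemma}\label{lem:zero}
For $\sigma>1$, the function $F(x;z):=\int_{\Ad_\fin}H_\fin(x,y)^{-z}\dd y$ is integrable on $\Ad_\fin$ and invariant under a compact open subgroup independent of $z$. Moreover:
\begin{enumerate}
\item If $x\in K$ has denominator $\nnn$, then $F(x;1+\eps)\ll\N\nnn^{-1-\eps}\N(\rad\nnn)^{-1}$.
\item For $a\in K^\times$, we have $\int_{\Ad_\fin}F(x;z)\psi(ax)\dd x=\zeta_K(2z-1)E(a;z)$. The function $E(a;z)$ is holomorphic and $O(\N a^{1/6+\eps})$ for $7/9\le\sigma\le2$. It vanishes unless $a$ lies in a fixed fractional ideal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=1+\eps$ and $\ell^2=q^j$. By \eqref{eq:fibre}, $h^0(x)\ll q^{-3j(1+\eps)/2}$. For good $v$, \eqref{eq:explicit} gives $h^0(x)=1+O(q^{-1-2\eps})$ if $j=0$, and $h^0(x)\ll q^{-2-3\eps}$ if $j=1$. This proves integrability and (1).

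The function $H_v$ is invariant under $(x,y)\mapsto(\lambda^2x,\lambda^3y)$ for $\lambda$ in an open subgroup of $\OO_v^\times$, which is all of $\OO_v^\times$ for good $v$. So for $j\ge1$, $h_j^0$ is invariant under translations of size a small multiple of $q^j$, and of size $q^{j-1}$ for good $v$. The function $h_0^0$ is invariant under $c\OO_v$, with $c$ as in the proof of Lemma \ref{lem:support}. This gives the invariance of $F$ and the vanishing in (2). It also shows that $\ft{h_j}(a,0)=0$ unless $j\le v(a)+O(1)$, and for good $v$ unless $j\le v(a)+1$.

Let $\sigma\ge7/9$. Then $h_j^0\ll q^{-5j/6}$ by \eqref{eq:fibre}, so $\ft{h_j}(a,0)\ll q^{j/6}$. For good $v$ and $j=v(a)+1\ge1$, the integral reduces to a Ramanujan sum and a quadratic Gauss sum over the residue field, and is $\ll q^{j/6-1/2}$. Hence $\ft h(a,0)\ll|a|^{-1/6}$ for all finite $v$. For good $v$ with $|a|=1$, \eqref{eq:explicit} gives
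\[
(1-q^{1-2z})\,\ft h(a,0)=1-r^2-qr^3(1-r)(1+u)=1+O(q^{-10/9}).
\]
Multiplying over $v$ proves (2).
\end{proof}

\section{The archimedean places}\label{sec:infinite}

Let $v\mid\infty$. A \emph{chart} is a map
\[
\Omega\to K_v^2,\qquad(\xi,\eta)\mapsto(x,y)=(L_v^2\xi,\ L_v^3\gamma(\xi)+M_v\eta),
\]
where $\Omega$ is a product of two open balls and $L_v,M_v$ are powers of $2$ with $1\le M_v\le L_v^3$. We require that either $\gamma=0$ and $M_v=L_v^3$, or $\gamma$ is a branch of $\xi^{3/2}$ and $|\xi|\gg1$ on $\Omega$. The pairs $(\Omega,\gamma)$ are taken from a fixed finite list.

A \emph{test function of frequency $R_v\ge1$} in this chart is a function $f_v(x,y)=\phi_v(\xi,\eta)$, extended by $0$, where $\phi_v\in C_c^\infty(\Omega)$ and $\partial^\alpha\phi_v\ll_\alpha R_v^{|\alpha|}$ for all multi-indices $\alpha$. In this section, we write $L,M,R$ for $L_v,M_v,R_v$.

\begin{lemma}\label{lem:decay}
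Let $f$ be a test function of frequency $R$, and put $\Delta_b:=(1+M|b|/R)^{-A}$. Then $f^b(x)\ll M^{d_v}\Delta_b$ and
\begin{align*}
\ft f(a,b)&\ll(L^2M)^{d_v}\bigl(1+M|a|/(RL)\bigr)^{-A}\Delta_b,\\
\ft f(a,0)&\ll(L^2M)^{d_v}(1+L^2|a|/R)^{-A},\\
Wf(b,k)&\ll|b|_v^{-1}(L^3R)^{d_v}(1+|k|/R^2)^{-A}\Delta_b .
\end{align*}
\end{lemma}

\begin{proof}
For complex $v$, all derivatives below are holomorphic Wirtinger derivatives. In the chart,
\[
\partial_y=M^{-1}\partial_\eta,\qquad\partial_x=L^{-2}\partial_\xi-LM^{-1}\gamma'\partial_\eta .
\]
As $L^{-2}\le L/M$, the first three bounds follow by partial integration. For the last one, consider the Tricomi operator
\[
\mathcal T:=9x\partial_y^2-4\partial_x^2=\frac{L^2}{M^2}(9\xi-4\gamma'^2)\partial_\eta^2+\frac{8\gamma'\partial_\xi\partial_\eta+4\gamma''\partial_\eta}{LM}-\frac4{L^4}\partial_\xi^2 .
\]
The first coefficient is $0$ or $9\xi L^{-4}$. So $R^{-2}\mathcal Tf$ is again a test function of frequency $R$. With $\kappa=\pm2\pi i$ defined by $\partial_t\psi(t)=\kappa\psi(t)$, we have $\ft{\mathcal Tf}=9\kappa b^2\partial_a\ft f-4\kappa^2a^2\ft f$. Partial integration in $a$ now gives
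\[
W(\mathcal Tf)(b,k)=\kappa^2k\,Wf(b,k).
\]
Integrating the bound for $\ft f(a,b)$ over $a$ yields $Wf(b,k)\ll|b|_v^{-1}(L^3R)^{d_v}\Delta_b$. Apply this to the functions $(R^{-2}\mathcal T)^nf$.
\end{proof}

Next we decompose $H_v^{-s}$ into test functions. The convexity of the norm takes the place of smoothness. Fix a smooth $w\ge0$, supported in $[1/2,2]$, with $\sum_{n\in\ZZ}w(2^{-n}t)=1$ for $t>0$.

\begin{lemma}\label{lem:decomposition}
There is a family of charts, with $O(1)$ members for each pair $(L,M)$, having the following property. Given $\tau\ge2$, for $|s|\le\tau$ and $0\le\Re s\le2$ we have
\[
H_v^{-s}=\sum_{\text{charts}}(L^3M)^{-d_vs}\sum_{\rho\in\{1,2,4,\dots\}}\phi_\rho .
\]
Here $\phi_\rho$ is a test function of frequency $\tau\rho$ in the chart, is holomorphic in $s$, and is supported where $H_v\asymp(L^3M)^{d_v}$. In each chart there are also test functions $\mu_\rho\ge0$ of frequency $\tau\rho$ with
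\[
\|\mu_\rho\|_1\ll\rho^{-1},\qquad|\phi_\rho|\ll\rho^{-1}\mu_{\rho'}\quad\text{for all }\rho'\le\rho .
\]
In particular, $\|\phi_\rho\|_\infty\ll\rho^{-1}$, $\|\phi_\rho\|_2\ll\rho^{-3/2}$ and $\|\mu_\rho\|_2\ll\rho^{-1/2}$. All these norms refer to the coordinates $(\xi,\eta)$.
\end{lemma}

\begin{proof}
Start from the partition of unity
\[
w\bigl((1+|x|^6+|y|^4)^{1/12}/L\bigr)\,w\bigl((1+|x^3-y^2|^2L^{-6})^{1/2}/M\bigr),\qquad L,M\in\{1,2,4,\dots\},
\]
in which only $M\ll L^3$ occurs. Fix a small $c>0$. Terms with $M>cL^3$ are assigned to the chart with the same $L$ and $\gamma=0$. On the support of a term with $M\le cL^3$, we have $|x|\asymp L^2$ and $y=\pm x^{3/2}+O(M)$. We split such a term by a fixed partition of unity in $\xi$ and by the sign, and assign the parts to charts with $\gamma\ne0$.

In every chart, $x/L^2$, $y/L^3$ and
\[
\frac{x^3-y^2}{L^3M}=\frac{L^3}M(\xi^3-\gamma^2)-2\gamma\eta-\frac M{L^3}\eta^2
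\]
have bounded derivatives of all orders in $(\xi,\eta)$. Hence so does each member $\chi\ge0$ of our partition. We choose $\Omega$ so that the support of $\chi$ has distance $\gg1$ from its boundary.

Let $n:=\|(y,x^3-y^2,1,-x)\|_v/(L^3M)$, viewed as a function on $\Omega$. Then $n\asymp1$ on the support of $\chi$. A norm is a supremum of real linear forms, so $n$ is a supremum of functions with uniformly bounded $C^2$-norms. Thus $n$ is uniformly Lipschitz, and $p\mapsto n(p)+C|p|^2$ is convex for some $C\ll1$. Take an even smooth probability density $\kappa$ on $K_v^2$, supported in the unit ball. For $|\delta|\le c'$, with $c'$ small, and $p$ near the support of $\chi$, put
\[
n_\delta(p):=\int\bigl(n(p+\delta p')+C|\delta p'|^2\bigr)\kappa(p')\dd p'.
\]
Then $\delta\mapsto n_\delta(p)$ is even and convex. For $\delta>0$ we have $n_\delta=n+O(\delta)\asymp1$, and $\partial^\alpha n_\delta\ll_\alpha\delta^{1-|\alpha|}$ if $|\alpha|\ge1$. Moving the convolution onto $\chi$ and using that $\kappa$ is even, we get $\int\chi\cdot(n_\delta-n)\ll\delta^2$.

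With $\delta:=c'/(\tau\rho)$, define $\phi_1:=\chi n_\delta^{-d_vs}$ and $\mu_1:=\chi$, and for $\rho\ge2$,
\[
\phi_\rho:=\chi\cdot(n_\delta^{-d_vs}-n_{2\delta}^{-d_vs}),\qquad\mu_\rho:=\chi\cdot\frac{n_{2\delta}-n_\delta}\delta .
\]
These are test functions of frequency $\tau\rho$, and $\sum_\rho\phi_\rho=\chi n^{-d_vs}$. By convexity, $0\le\mu_\rho\le\mu_{\rho'}\ll\mu_1$ for $2\le\rho'\le\rho$. For $\rho\ge2$ we have $|\phi_\rho|\ll\tau\delta\mu_\rho\ll\rho^{-1}\mu_\rho$ and $\|\mu_\rho\|_1\ll\delta$.
\end{proof}

\section{Summations}\label{sec:sums}

We compare both $Z(s)=\cN(H^{-s})$ and $I(s)$ with $Z_0(s):=\cM(H^{-s})$.

\begin{lemma}\label{lem:convergence}
$Z(s)$, $Z_0(s)$ and $I(s)$ converge absolutely for $\Re s>1$.
\end{lemma}

\begin{proof}
For $I(s)$, use \eqref{eq:fibre} and Lemma \ref{lem:zero}. These also give
\[
Z_0(1+\eps)\ll\sum_\nnn\frac1{\N\nnn^{1+\eps}\N(\rad\nnn)}\sum_{x\in\nnn^{-1}}\prod_{v\mid\infty}\max\{1,|x|_v\}^{-3/2}.
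\]
By Lemma \ref{lem:box}, the inner sum is $\ll\N\nnn$ and the outer sum converges. A translation $y\mapsto y+t$ acts on $(y,x^3-y^2,1,-x)$ by a matrix with entries in $\ZZ[t]$. So $H(x,y+t)\ll H(x,y)$ for $t$ in a relatively compact fundamental domain of $\Ad/K$, and $Z(1+\eps)\ll Z_0(1+\eps)$.
\end{proof}

\subsection{Three estimates for test functions}
For each $v\mid\infty$, let $f_v$ be a test function of frequency $R_v$ in some chart. With products over $v\mid\infty$, write
\[
f:=\prod f_v,\quad\phi:=\prod\phi_v,\quad L:=\prod L_v^{d_v},\quad M:=\prod M_v^{d_v},\quad Q:=\prod R_v^{d_v}.
\]
Let $D(x):=\prod_{v\nmid\infty}\max\{1,|x|_v\}$. For $X,Y\in2^\ZZ$, $|s|\le\tau$ and $0\le\Re s\le2$, put
\begin{equation}\label{eq:Phi}
\Phi:=f\cdot\Phi_\fin,\qquad\Phi_\fin:=\Bigl(\frac{H_\fin}Y\Bigr)^{-s}w\Bigl(\frac{H_\fin}Y\Bigr)w\Bigl(\frac DX\Bigr),\qquad B:=YL^3M .
\end{equation}
This is a Schwartz--Bruhat function. It vanishes unless $1\le X\ll Y$.

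In this subsection we assume that $2\le\tau\le B^2$ and $R_v\le B^2$ for all $v$. The symbol $\lesssim$ means $\ll$ up to a factor $B^{O(\eps)}$. Lemma \ref{lem:box}(2), applied in the variable $y$, gives
\begin{equation}\label{eq:bsum}
\sum_{b\in\ccc}|f^b(x)|^2\ll M^2\|\phi\|_\infty^2,\qquad\sum_{b\in\ccc}\|f^b\|_2^2\ll L^2M^2\|\phi\|_2^2 .
\end{equation}

\begin{prop}\label{prop:A}
We have $\cD(\Phi)\lesssim(B^{1/2}Q^2\tau^{d/4}+B^{2/3}Q^{5/4})\|\phi\|_2+1$.
\end{prop}

\begin{proof}
We use Proposition \ref{prop:formula}, with $W\Phi=Wf\cdot W\Phi_\fin$. The Mellin transform $\widetilde w$ of $w$ is entire and decays rapidly in vertical strips. Mellin inversion gives
\begin{equation}\label{eq:mellin}
W\Phi_\fin(b,k)=\frac1{(2\pi i)^2}\int_{(0)}\int_{(2)}\widetilde w(z-s)\widetilde w(z')Y^zX^{z'}\prod_{v\nmid\infty}Wh_v(b,k)\dd z\dd z'.
\end{equation}
The interchanges of integrals are justified by \eqref{eq:L1} and Lemmas \ref{lem:ramified} and \ref{lem:zero}. By Lemma \ref{lem:support}, only $b,k\in\ccc$ contribute. For these, the product is $\Lambda(b,k)\Pi(b,k)$, where $\Pi(b,k):=\prod_{v\in\Sigma_b}Wh_v(b,k)$. In particular, $W\Phi_\fin(b,k)\ll Y^2\N b^2$.

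By Lemma \ref{lem:decay}, at the cost of an error $O(1)$ we may restrict the sums to
\begin{equation}\label{eq:ranges}
|b_v|\le B^\eps R_v/M_v,\qquad|k_v|\le B^\eps R_v^2\qquad(v\mid\infty).
\end{equation}
At the same cost we may replace $Wf$ by the function $W'f$ in which the integral is restricted to $|a_v|\le B^\eps R_vL_v/M_v$. Put
\[
T:=\frac{QL}M,\qquad\omega(b):=\prod_{v\in\Sigma_b}(q_v|b|_v)^{-1}=\N b\prod_{v\in\Sigma_b}q_v^{-1}.
\]
In the range \eqref{eq:ranges} we have $\N k\lesssim Q^2$ and, using Lemma \ref{lem:box}(3),
\begin{equation}\label{eq:omega}
1\ll\N b\lesssim Q/M\le\min\{Q,T\},\qquad\sum_b\omega(b)/\N b\lesssim1 .
\end{equation}
Let $\sum^\square_k$ denote the sum over those $k$ for which $-k$ is a square, including $k=0$.

\emph{The archimedean factor.} The function $k\mapsto W'f(b,k)$ is the Fourier transform of a function of $L^2$-norm at most $\|f^b\|_2$, supported in a box of size $\asymp B^{d\eps}T/\N b^2$. By Lemma \ref{lem:box}(1) and (2),
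\begin{equation}\label{eq:archsum}
\begin{aligned}
\sum_k|W'f(b,k)|^2&\lesssim\Bigl(\frac T{\N b^2}+1\Bigr)\|f^b\|_2^2,\\
\sideset{}{^\square}\sum_k|W'f(b,k)|^2&\lesssim\Bigl(\frac T{\N b^2}+\frac{T^{1/2}}{\N b}\Bigr)\|f^b\|_2^2 .
\end{aligned}
\end{equation}

\emph{The factor $\Pi$.} Let $\Re z\ge1/2+\eps$. Expand $\Pi$ as the sum over all tuples $(j_v)_{v\in\Sigma_b}$ of $\prod_vWh_{v,j_v}(b,k)$. By Lemma \ref{lem:support}, such a term is periodic in $k$ modulo an ideal $\mmm\subset\ccc$, supported on $\Sigma_b$, with
\[
\N\mmm\ll\N b^2\prod_{v\in\Sigma_b}\max\{1,|b|_vq_v^{j_v/2}\}.
\]
Each class modulo $\mmm$ contains $\lesssim1+Q^2/\N\mmm$ of our $k$. By the Chinese remainder theorem and \eqref{eq:plancherel}, the sum over $k$ of the squared modulus of the term is $\lesssim(\N\mmm+Q^2)\prod_v\|h_{v,j_v}^b\|_2^2$. Minkowski's inequality, \eqref{eq:ramified} and $\N b\lesssim Q$ now give the first of the bounds
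\begin{equation}\label{eq:finsum}
\sum_k|\Pi(b,k)|^2\lesssim Q^2\omega(b),\qquad\sideset{}{^\square}\sum_k|\Pi(b,k)|^2\lesssim\min\{Q^2,Q\,\N b^2\}\,\omega(b).
\end{equation}
For the second, use also that the sum has $\lesssim Q$ terms, each $\lesssim\N b^2\omega(b)$ by Lemma \ref{lem:ramified}.

\emph{Nonsquares.} If $-k$ is not a square, we move the inner contour in \eqref{eq:mellin} to $\Re z=1/2+\eps$. Apply the Cauchy--Schwarz inequality in $k$ and then in $b$. By \eqref{eq:bsum} and \eqref{eq:omega}--\eqref{eq:finsum},
\[
\sum_{b,k}|W'f(b,k)\Pi(b,k)|\lesssim LM\|\phi\|_2\,(TQ^2)^{1/2}=Q^{3/2}(L^3M)^{1/2}\|\phi\|_2,
\]
uniformly in $z,z'$. By Lemma \ref{lem:unramified}, the remaining factors and the integration contribute $\lesssim Y^{1/2}Q^{1/2}\tau^{d/4}$. This gives the first term of the claim.

\emph{Squares.} If $-k$ is a square, we move the contour to $\Re z=2/3+\eps$, where $\Lambda(b,k)\ll1$. The minimum in \eqref{eq:finsum} is at most $Q^2$ and at most $Q^{3/2}\N b$. So the same argument gives the contribution
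\begin{align*}
&\lesssim Y^{2/3}LM\|\phi\|_2\,(TQ^{3/2}+T^{1/2}Q^2)^{1/2}\\
&\le Y^{2/3}Q^{5/4}(L^{3/2}M^{1/2}+L^{5/4}M^{3/4})\|\phi\|_2 .
\end{align*}
As $1\le M\le L^3$, the last bracket is $\ll(L^3M)^{2/3}$.
\end{proof}

The second estimate treats each conic $x=\mathrm{const}$ separately.

\begin{lemma}\label{lem:B}
We have $\cD(\Phi)\lesssim B^{1/2}X^{5/4}L^{1/2}Q^{1/2}\|\phi\|_\infty+1$.
\end{lemma}

\begin{proof}
Poisson summation in $y$ gives $\cD(\Phi)=\sum_x\sum_{b\ne0}f^b(x)\Phi_\fin^b(x)$. The denominator $\nnn$ of $x$ has norm $\asymp X$, so $\ll X^2L^2$ values of $x$ occur. Write
\[
\Phi_\fin^b(x)=\frac{w(D(x)/X)}{2\pi i}\int_{(2)}\widetilde w(z-s)Y^z\prod_{v\nmid\infty}h_v^b(x)\dd z,
\]
with $z'=0$. Only $b\in\ccc$ contribute. By \eqref{eq:unit} and Lemma \ref{lem:ramified}, we can move the contour to $\Re z=1/2+\eps$, and we obtain
\[
\Phi_\fin^b(x)\lesssim\N b^\eps\,Y^{1/2}X^{-3/4}\prod_{v\mid\nnn}|b|_v^{-1/2}.
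\]
As before, we may restrict $b$ to the range \eqref{eq:ranges}. Let $\eee$ run over the integral ideals of norm $\lesssim Q$ all of whose prime factors divide $\nnn$. There are $\lesssim1$ of them. By Lemma \ref{lem:box}(1),
\[
\sum_{b\ne0}\prod_{v\mid\nnn}|b|_v^{-1}\ll\sum_\eee\N\eee\sum_{0\ne b\in\ccc\eee}1\lesssim Q/M .
\]
By \eqref{eq:bsum} and the Cauchy--Schwarz inequality, each $x$ therefore contributes $\lesssim Y^{1/2}X^{-3/4}(QM)^{1/2}\|\phi\|_\infty$.
\end{proof}

\begin{lemma}\label{lem:C}
If $\phi\ge0$, $s=0$ and $XL^2\ge QB^\eps$, then $\cM(\Phi)\lesssim B\|\phi\|_1+1$.
\end{lemma}

\begin{proof}
Since $w(H_\fin/Y)\ll(Y/H_\fin)^{1+\eps}$, Lemma \ref{lem:zero}(1) gives
\[
\cM(\Phi)\lesssim Y\sum_{\N\nnn\asymp X}\frac1{\N\nnn^{1+\eps}\N(\rad\nnn)}\sum_{x\in\nnn^{-1}}f^0(x).
\]
By Poisson summation, the inner sum is $\ll\N\nnn\sum_a|\ft f(a,0)|$, where $a$ runs over the product of $\nnn$ and the inverse different. For $a\ne0$ we have $\N a\gg X\ge B^\eps Q/L^2$, so $|a_v|\gg B^{\eps/d}R_v/L_v^2$ for some $v\mid\infty$. These terms contribute $O(1)$ in total, by Lemma \ref{lem:decay}. Finally, $\ft f(0,0)=L^2M\|\phi\|_1$, and we sum over $\nnn$ with Lemma \ref{lem:box}(3).
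\end{proof}

\subsection{Summation over the test functions}
Theorem \ref{thm:key} is the sum of the next two propositions.

\begin{prop}\label{prop:bnonzero}
The function $Z(s)-Z_0(s)$ continues holomorphically to $\Re s>7/9$. It is $O(|s|^d)$ for $7/9+\eps\le\Re s\le2$.
\end{prop}

\begin{proof}
Fix $\tau\ge2$, and let $|s|\le\tau$, $0\le\Re s\le2$. By Lemma \ref{lem:decomposition}, $H^{-s}=\sum B^{-s}\Phi$, with $\Phi$ and $B$ as in \eqref{eq:Phi}. The sum runs over $X$, $Y$ and, for each $v\mid\infty$, over a chart and an index $\rho_v$. With $\rho:=\prod_{v\mid\infty}\rho_v$, we have
\[
R_v=\tau\rho_v,\qquad Q\le\tau^d\rho^2,\qquad\|\phi\|_\infty\ll\rho^{-1},\qquad\|\phi\|_2\ll\rho^{-3/2}.
\]
For $\Re s>1$, dominated convergence gives $Z(s)-Z_0(s)=\sum B^{-s}\cD(\Phi)$. Each term is holomorphic in $s$. The number $B\gg1$ is a power of $2$, and each value arises from $\ll B^\eps$ choices of $X$, $Y$ and charts. As $\tau$ is arbitrary, it suffices to show for each such choice that
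\begin{equation}\label{eq:goal}
\sum_{(\rho_v)}\sup_s|\cD(\Phi)|\lesssim B^{7/9}\tau^d .
\end{equation}

Put $\rho_0:=B^{1/9}\tau^{-d/2}$, so that the right-hand side is $B\rho_0^{-2}$. Since $H\asymp B$ on the support of $\Phi$, Lemma \ref{lem:convergence} gives $\cD(\Phi)\lesssim B/\rho$. This proves \eqref{eq:goal} if $\rho_0<1$. It also shows that the terms with $\rho>B$ contribute $\lesssim1$. So assume that $\rho_0\ge1$ and $\rho\le B$. Then $\tau,R_v\le B^2$, and there are $\lesssim1$ tuples $(\rho_v)$. We distinguish three cases.

If $\rho\le\rho_0$, then Proposition \ref{prop:A} gives
\begin{equation}\label{eq:case1}
\cD(\Phi)\lesssim B^{1/2}\tau^{9d/4}\rho_0^{5/2}+B^{2/3}\tau^{5d/4}\rho_0\ll B^{7/9}\tau^d .
\end{equation}

If $XL^2\le B^{2/9+\eps}$, then Lemma \ref{lem:B} gives $\cD(\Phi)\lesssim B^{1/2+5/18}\tau^{d/2}\le B^{7/9}\tau^d$.

Finally, let $\rho>\rho_0$ and $XL^2>B^{2/9+\eps}$. Choose powers of two $1\le\rho_v'\le\rho_v$ whose product lies in $(\rho_0/2,\rho_0]$. Let $\Phi'\ge0$ be the function \eqref{eq:Phi} with $s=0$ and with $\phi':=\prod_v\mu_{\rho_v'}$ in place of $\phi$. Then $|\Phi|\ll\rho_0^{-1}\Phi'$. Since $\cN$ and $\cM$ are positive functionals,
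\[
\cD(\Phi)\ll\rho_0^{-1}\bigl(\cN(\Phi')+\cM(\Phi')\bigr)=\rho_0^{-1}\bigl(\cD(\Phi')+2\cM(\Phi')\bigr).
\]
The parameter $Q$ of $\Phi'$ is at most $\tau^d\rho_0^2=B^{2/9}$. Moreover, $\|\phi'\|_2\ll\rho_0^{-1/2}$ and $\|\phi'\|_1\ll\rho_0^{-1}$. By Proposition \ref{prop:A}, $\rho_0^{-1}\cD(\Phi')$ satisfies the bound \eqref{eq:case1}. By Lemma \ref{lem:C}, $\rho_0^{-1}\cM(\Phi')\lesssim B\rho_0^{-2}$.
\end{proof}

\begin{prop}\label{prop:bzero}
The function $Z_0(s)-I(s)$ continues holomorphically to $\Re s>7/9$, except for at most a simple pole at $s=1$. It is $O(|s|^d)$ for $7/9<\Re s\le2$ and $|s-1|\ge\eps$.
\end{prop}

\begin{proof}
Again let $|s|\le\tau$, but decompose only the archimedean factors. For $\Re s>1$, Lemma \ref{lem:zero} allows Poisson summation for the function $f^0(x_\infty)F(x_\fin;s)$ on $\Ad$. Hence
\[
Z_0(s)-I(s)=\zeta_K(2s-1)\sum_{\text{charts}}\sum_{(\rho_v)}(L^3M)^{-s}\sum_{a\in K^\times}E(a;s)\ft f(a,0),
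\]
where $a$ runs over a fixed fractional ideal. Now let $\Re s\ge7/9$. By Lemma \ref{lem:decay}, we may restrict the inner sum to $|a_v|\le(LQ)^\eps R_v/L_v^2$, with an error $O((LQ)^{-1})$. Then $\N a$ and the number of terms are both $\ll(LQ)^{d\eps}Q/L^2$. Lemma \ref{lem:box}(2) gives $\sum_a|\ft f(a,0)|^2\ll L^4M^2\|\phi\|_2^2$. So the restricted sum, multiplied by $(L^3M)^{-s}$, is
\[
\ll(LQ)^{O(\eps)}(L^3M)^{-7/9}(Q/L^2)^{2/3}L^2M\|\phi\|_2\ll(L\tau\rho)^{O(\eps)}\tau^{2d/3}L^{-1}\rho^{-1/6}.
\]
Here we used $M\le L^3$. Thus the sum over the charts and over $(\rho_v)$ converges uniformly, and it is $\ll\tau^{2d/3+O(\eps)}$. By convexity, $\zeta_K(2s-1)\ll\tau^{d/4}$ away from $s=1$.
\end{proof}

\section{The height integral}\label{sec:integral}

From now on, $\sigma:=\Re s$, $u:=q^{1-s}$ and $r:=q^{-s}$.

\begin{lemma}\label{lem:good}
For good $v$ and $\sigma>5/6$,
\[
I_v(s)=\frac{(1-r)\,G(u,r)}{(1-ur)(1-u^2r)(1-u^5r)},
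\]
where
\begin{multline*}
G(u,r):=1+(1+u^2+2u^3+u^4)r-(2u+3u^2+2u^3+3u^4+2u^5)r^2\\
+(u^2+2u^3+u^4+u^6)r^3+u^6r^4 .
\end{multline*}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:explicit} over $x$, and using $1/q=r/u$, we get
\[
I_v(s)=A_0+\Bigl(1-\frac ru\Bigr)\Bigl(\frac{u^2r(1-r)(1+u)}{(1-ur)(1-u^5r)}+\frac{u^5r(A_0-A_1)}{1-u^5r}+\frac{u^2rA_1}{1-u^2r}\Bigr).
\]
It remains to put this over a common denominator.
\end{proof}

In particular, $I_v(1)=1+7/q+1/q^2$, as in \cite{BBD,DF}.

\begin{lemma}\label{lem:bad}
For every place $v$, the integral $I_v(s)$ converges absolutely for $\sigma>5/6$. It continues meromorphically to $\sigma>2/3$, with poles only on the line $\sigma=5/6$.
\end{lemma}

\begin{proof}
Convergence follows from \eqref{eq:fibre}, which also shows that the part $|x|_v\le1$ is holomorphic for $\sigma>1/2$. Let $|x|_v>1$, $g:=x^3-y^2$ and $c:=\|(0,1,0,0)\|_v^{d_v}$. If $m$ is large, then $H_v=c|g|_v(1+O(m^{-1/2}))$ by \eqref{eq:size}. For all $y$, both $H_v$ and $|g|_v$ are $\gg\ell^3\min_\pm|y\pm x^{3/2}|_v$. Therefore, locally uniformly in the strip $1/2<\sigma<1$,
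\[
\int_{K_v}\bigl|H_v^{-s}-(c|g|_v)^{-s}\bigr|\dd y\ll\ell^{-3\sigma}=|x|_v^{-3\sigma/2}.
\]
This is integrable over $|x|_v>1$ if $\sigma>2/3$. By homogeneity, $\int|g|_v^{-s}\dd y=\beta(s)|x|_v^{3/2-3s}$, where $\beta$ is holomorphic in the strip and depends only on the square class of $x$. The integral of $|x|_v^{3/2-3s}$ over the part $|x|_v>1$ of a square class is an entire function divided by $6s-5$ or by $1-q^{5-6s}$.
\end{proof}

The following zeta factors also appear, for $K=\QQ$, in \cite[Theorem 2]{BBD}:
\[
\Xi(s):=\frac{\zeta_K(2s-1)\zeta_K(3s-2)^2\zeta_K(4s-3)^2\zeta_K(5s-4)\zeta_K(6s-5)\zeta_K(14s-11)^2}{\zeta_K(7s-5)^4\zeta_K(8s-6)^4\zeta_K(9s-7)^2\zeta_K(10s-8)}.
\]
We recall that $\zeta_K$ has $\asymp T\log T$ zeros with imaginary part in $(0,T]$, for large $T$ \cite[Chapter 5]{IK}.

\begin{prop}\label{prop:I}
The function $I(s)$ continues meromorphically to $\sigma>4/5$, and the line $\sigma=4/5$ is its natural boundary. We have $I=\Xi\cdot J$, where $J$ is holomorphic for $\sigma>11/13$ and bounded for $11/13+\eps\le\sigma\le2$. For the usual Weil height, $J$ is bounded for $\sigma\ge11/13+\eps$ and tends uniformly to a positive limit as $\sigma\to\infty$.
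\end{prop}

\begin{proof}
\emph{Continuation.} Every monomial $u^ir^j$ of $G$ has $i\le4j$. So there are unique integers $e_{ij}$ such that, as power series in $r$,
\[
G(u,r)=\prod_{j\ge1}\prod_{0\le i\le4j}(1-u^ir^j)^{-e_{ij}}.
\]
Let $G_n:=G\cdot\prod_{j\le n}\prod_i(1-u^ir^j)^{e_{ij}}$. For $\sigma\ge4/5+\eps$, we have $G_n=1+O_n(\max\{q^{4-5\sigma},q^{-\sigma}\}^{n+1})$. Let $\zeta^*$ be $\zeta_K$ without its Euler factors at the bad places. Then
\begin{multline}\label{eq:product}
I(s)=\frac{\zeta^*(2s-1)\zeta^*(3s-2)\zeta^*(6s-5)}{\zeta^*(s)}\prod_{j\le n}\prod_i\zeta^*((i+j)s-i)^{e_{ij}}\\
\times\prod_{v\text{ good}}G_n(q_v^{1-s},q_v^{-s})\prod_{v\text{ bad or }v\mid\infty}I_v(s).
\end{multline}
For $n\ge1$, the infinite product converges absolutely when $(n+1)(5\sigma-4)>1$. With Lemma \ref{lem:bad}, this continues $I$ to $\sigma>4/5$.

\emph{The factor $J$.} Comparing coefficients gives
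\begin{align*}
\textstyle\sum_ie_{i1}u^i&=1+u^2+2u^3+u^4,\\
\textstyle\sum_ie_{i2}u^i&=-(1+2u+4u^2+4u^3+5u^4+4u^5+4u^6+2u^7+u^8).
\end{align*}
Modulo monomials with $i\le4j-2$, we have $G\equiv(1+u^4r)(1+2u^3r/(1+u^4r))$. Hence $e_{11,3}=2$, and $e_{4j,j}=0$ for $j\ge3$. This accounts for all pairs with $(i+1)/(i+j)>11/13$. The remaining zeta factors converge absolutely for $\sigma>11/13$, so the claims on $J$ follow from \eqref{eq:product} with $n=4$. For the Weil height, note that $H_v\ge1$, with equality on a set of positive measure.

\emph{The natural boundary.} Put $\lambda:=q^{-1/5}$ and $\vartheta:=q^{4/5-s}$, so that $u=\vartheta/\lambda$ and $r=\lambda^4\vartheta$. Then $G$ is a polynomial in $\lambda$ and $\vartheta$, namely
\[
G=1+\vartheta^5+2\lambda\vartheta^4+O(\lambda^2).
\]
It has a root $\vartheta(\lambda)=e^{\pi i/5}-\frac25\lambda+O(\lambda^2)$ that is analytic near $\lambda=0$. Thus $G(q^{1-s},q^{-s})$ vanishes along a vertical progression with difference $2\pi i/\log q$ and real part
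\[
\sigma_q=\frac45-\frac{\log|\vartheta(\lambda)|}{\log q},\qquad\text{where}\quad-\log|\vartheta(\lambda)|=\tfrac25\cos(\tfrac\pi5)\lambda+O(\lambda^2).
\]
The last function is real analytic, so it is positive and increasing for small $\lambda>0$. For large $q$, the number $\sigma_q$ therefore exceeds $4/5$ and decreases strictly with $q$.

Fix a real $t_0\ne0$, let $T$ be large, and put $\delta:=T^{-1/4}$. By the prime ideal theorem, the $q_v$ with $v$ good take $\gg T/\log T$ distinct values in $[T,2T]$. We obtain that many distinct zeros $s_0$ of local factors, all with $\Re s_0\ge4/5+\delta$ and $|s_0-4/5-it_0|\ll1/\log T$.

By \eqref{eq:product} with large $n$, such a point $s_0$ is a zero of $I$, unless $(i+j)s_0-i$ is a nonreal zero of $\zeta_K$ for some pair $(i,j)$. That requires $(4j-i)/5+(i+j)\delta<1$, which leaves $O(\delta^{-1})$ pairs. Each pair excludes $O_{t_0}(\delta^{-1}\log T)$ points. Altogether only $O_{t_0}(T^{1/2}\log T)$ points are excluded. So the zeros of $I$ accumulate at $4/5+it_0$, and hence at every point of the line $\sigma=4/5$. As $I$ is not identically zero, it cannot be meromorphic at any of these points.
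\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $7/9<4/5$, part (1) follows from Lemma \ref{lem:convergence}, Theorem \ref{thm:key} and Proposition \ref{prop:I}.

For (2), define $P$ by $BP(\log B)=\operatorname{Res}_{s=1}Z(s)B^s/s$. As $Z-I$ has at most a simple pole, $P$ has degree $6$ and leading coefficient $\lim_{s\to1}(s-1)^7I(s)/6!$. This equals $c_{S,H}$, because $6!\cdot2\cdot3^2\cdot4^2\cdot5\cdot6=6220800$.

Heath-Brown \cite{HB} proved that $\zeta_K(1/2+it)\ll|t|^{d/6+\eps}$ for $|t|\ge1$. By the Phragm\'en--Lindel\"of principle, $\zeta_K(1-\alpha+it)\ll|t|^{d\alpha/3+\eps}$ for $0\le\alpha\le1/2$. Since $2+3+3+4+4+5+6=27$, Proposition \ref{prop:I} shows that $I(s)\ll|s|^{3d/4+\eps}$ for $11/12\le\sigma\le2$, away from its only pole $s=1$.

For $T\ge2$, choose smooth functions $w_-\le\mathbf 1_{[0,1]}\le w_+$ on $[0,\infty)$ that agree with $\mathbf 1_{[0,1]}$ outside $[1-1/T,1+1/T]$ and satisfy $w_\pm^{(n)}\ll_nT^n$. For $1/2\le\sigma\le2$, their Mellin transforms satisfy
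\[
\widetilde w_\pm(s)=s^{-1}+O(T^{-1}),\qquad\widetilde w_\pm(s)\ll|s|^{-1}(1+|s|/T)^{-A}.
\]
The number $N_{U,H}(B)$ lies between the two integrals $\frac1{2\pi i}\int_{(2)}Z(s)\widetilde w_\pm(s)B^s\dd s$. We move the contour to $\sigma=11/12$ for $I$, and to $\sigma=7/9+\eps$ for $Z-I$. This gives
\[
N_{U,H}(B)-BP(\log B)\ll B^{1+\eps}T^{-1}+B^{11/12}T^{3d/4+\eps}+B^{7/9+\eps}T^d .
\]
Now take $T=2B^{1/(9d+12)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The sum equals $\frac1{2\pi i}\int_{(2)}\Gamma(s)Z(s)B^s\dd s$. Let $\sigma_0:=(8+\Theta_K)/10+\eps$, so that $\sigma_0>17/20>11/13$. For $\sigma\ge\sigma_0$, all arguments in the denominator of $\Xi$ have real part at least $\Theta_K+\eps$. In that half-plane, $1/\zeta_K$ is holomorphic, and it has polynomial growth by the Borel--Carath\'eodory theorem applied to $\log\zeta_K$. The double pole of $\zeta_K(14s-11)^2$ at $s=6/7$ is cancelled by $\zeta_K(7s-5)^{-4}$. So in the strip $\sigma_0\le\sigma\le2$, the function $Z$ has polynomial growth and its only pole is $s=1$. Moving the contour to $\sigma=\sigma_0$ proves the asymptotic formula.

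If either error term were $O(B^\theta)$ with $\theta<17/20$, then taking Mellin transforms would show that $Z$ has no nonreal pole with $\sigma\ge17/20$. We show that such poles exist.

Under our hypotheses, only $O(T)$ zeros of $\zeta_K$ with imaginary part in $(0,T]$ have real part outside $[0.49,0.51]$. For $\Theta_K=1/2$ there are none. For abelian $K$, this follows from the functional equation and the theorem of Bohr and Landau \cite{BL} that a Dirichlet $L$-function has $O(T)$ zeros of height at most $T$ to the right of any fixed line $\sigma=\sigma_1>1/2$.

Consider the rectangle $0.85\le\sigma\le0.851$, $1\le\Im s\le T$. It contains $\gg T\log T$ zeros of $\zeta_K(10s-8)$. On it, all arguments in the numerator of $\Xi$ have real part outside $[0.49,0.51]$, so the numerator has $O(T)$ zeros there. By Proposition \ref{prop:I} and Jensen's formula, applied to discs of a fixed radius centered on a vertical line far to the right, $J$ also has $O(T)$ zeros there. Hence $I$ has poles in the rectangle when $T$ is large. By Theorem \ref{thm:key}, so does $Z$.
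\end{proof}

\end{document}
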